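# Stable formation of oscillatory BKL singularities in vacuum without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every spacetime dimension from 4 to 10 we construct an open set of real-analytic vacuum initial data, with no symmetry assumption, whose developments have oscillatory curvature singularities of the kind predicted by Belinskii, Khalatnikov and Lifshitz. Along a large set of timelines the solution passes through infinitely many Kasner epochs, linked by the cosmological billiard. In 3+1 dimensions this set has full Hausdorff dimension. In the higher dimensions it has positive measure.

## 1. Introduction

### Known results

Belinskii, Khalatnikov and Lifshitz [BKL] proposed that the general spacelike vacuum singularity is local and oscillatory. Oscillations are predicted in spatial dimensions $3\le d\le9$ [DHS], where they should follow a hyperbolic billiard [DHN, DB]. The rigorous results are as follows.

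- **Homogeneous solutions.** Ringström [R] proved the Bianchi IX attractor theorem. Solutions following infinite chains of bounces were constructed in [B, LHWG, RT1]. Béguin and Dutilleul [BD] showed that such solutions have positive measure.
- **Inhomogeneous solutions with symmetry.** Berger and Moncrief [BM] transformed Mixmaster solutions into a finite-parameter family of oscillatory $U(1)$-symmetric solutions. Li [L] proved that bounces occur in Gowdy and surface symmetry, where the final behaviour is not oscillatory.
- **Bounces without symmetry.** Reiterer and Trubowitz [RT2] constructed one bounce as a formal power series. Petersen [P] described the linear instability of Kasner spacetimes.
- **Non-oscillatory regimes.** With a scalar field, or in vacuum with $d\ge10$, there are general analytic solutions [AR, DHRW] and stability theorems [FRS].

To my knowledge, no open set of inhomogeneous data was known to produce infinitely many bounces; compare [FG, §1.3].

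### The result

On $\mathbb R^d$, with standard basis $e_a$, put
$$\sigma(\beta)=\sum_a\beta^a,\qquad G(\beta,\beta')=\sum_a\beta^a\beta'^a-\sigma(\beta)\sigma(\beta').$$
The form $G$ is Lorentzian. A causal vector is *future* if $\sigma>0$. Let
$$h_0=e_1-e_{d-1}-e_d,\quad h_i=e_{i+1}-e_i\ \ (1\le i<d),\quad \alpha_i=G(h_i,\cdot),\quad S_i=1-h_i\alpha_i .$$
Thus $\alpha_0=2\beta^1+\beta^2+\dots+\beta^{d-2}$ (just $2\beta^1$ if $d=3$), $\alpha_i=\beta^{i+1}-\beta^i$, and $\alpha_i(h_i)=2$.

For $3\le d\le 9$ the basis $\Lambda_i$ dual to the $\alpha_i$ is future causal. The chamber $\{\alpha_i\ge0\text{ for all }i\}$ meets the hyperbolic space $\{G(\beta,\beta)=-1,\ \sigma>0\}$ in a simplex of finite volume, which is a fundamental domain for the group generated by the reflections $S_i$ [DHN].

A *billiard orbit* is a future null broken line in the chamber, with velocities $v^*_{k+1}=S_{i_k}v^*_k$, where $i_k$ is the wall hit. The vectors $v_k^*/\sigma(v_k^*)$ are Kasner exponents. The reflections $S_i$ with $i\geq1$ only permute them. For $d=3$, $S_0$ is the BKL map
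$$(p_1,p_2,p_3)\mapsto(-p_1,\ p_2+2p_1,\ p_3+2p_1)/(1+2p_1).$$

By *vacuum data on a polydisc* $\mathbb D\subset\mathbb C^d$ with real centre we mean a Riemannian metric $g$ and second fundamental form $\chi$ on $\mathbb D\cap\mathbb R^d$ that solve the vacuum constraints and extend holomorphically to $\mathbb D$. The topology is that of uniform convergence of $(g,\partial g,\chi)$ on $\mathbb D$.

**Theorem.** *Let $3\le d\le 9$ and $\varepsilon>0$. There are a polydisc $\mathbb D$, a cube $Q\subset\mathbb D\cap\mathbb R^d$ and a nonempty open set $\mathcal U$ of vacuum data on $\mathbb D$ with the following property. For every element of $\mathcal U$ there is a Borel set $E\subset Q$ with*
$$\dim_H E=3\quad\text{if }d=3,\qquad\qquad |E|\ge(1-\varepsilon)|Q|\quad\text{if }4\le d\le9 .$$
*A region of the maximal globally hyperbolic development, with metric $-N^2dt^2+g(t)$, contains the timelines $\gamma_x=[0,\infty)\times\{x\}$ for $x\in E$. Each of them satisfies:*

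*(a) **Singularity.** $\gamma_x$ has finite length, and the Kretschmann scalar is unbounded along it.*

*(b) **Infinitely many bounces.** There is an infinite billiard orbit, depending on $x$ and with $i_k=0$ infinitely often, that describes the eigenvalues of $\chi/\operatorname{tr}\chi$ along $\gamma_x$ up to order and $o(1)$. For $2k\le t\le 2k+2$ they equal $v_k^*/\sigma(v_k^*)$ if $i_k\neq0$. If $i_k=0$ they traverse the segment from $v_k^*/\sigma(v_k^*)$ to $v_{k+1}^*/\sigma(v_{k+1}^*)$.*

*(c) **Oscillation.** Along $\gamma_x$, the ratio $\mathrm{Scal}(g(t))/(\operatorname{tr}\chi)^2$ has $\limsup=0$ and $\liminf<0$.*

*(d) **Locality.** The causal past of $\gamma_x$ meets $\{t\ge T\}$ in a set whose spatial coordinate diameter tends to $0$ as $T\to\infty$.*

The spacetime is analytic. The time function is only piecewise analytic, since the lapse jumps at integer $t$. As $\mathcal U$ is open among all analytic solutions of the constraints, these solutions have the full number of free functions.

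The theorem is not the full BKL conjecture. The data are analytic and local in space, nothing is claimed about timelines outside $E$, and for $d=3$ we do not obtain positive measure.

### Method

We evolve towards the singularity one bounce at a time, on shrinking complex polydiscs. A new lapse at each step makes the bounce simultaneous across the polydisc. The shrinking costs powers of the logarithmic scale factors, while the neglected terms are exponentially small in them.

The main difficulty is that each bounce alters the coefficients of the other walls by terms with spatial derivatives. A coefficient could then vanish and create a spike. For $d\ge4$ we show that these terms never reach the dominant walls directly. For $d=3$ they do, and they are not summable. There we show that they telescope to first order and have a favourable sign at second order (Section 7).

## 2. The equations

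We use Iwasawa variables, as in [DHN, DB]. Write
$$g=\sum_a e^{-2\beta^a}\theta^a\otimes\theta^a,\qquad\theta=\mathcal N\,dx,$$
with $\mathcal N$ upper unitriangular. Let $X_a$ be the dual frame and $C^a_{bc}=d\theta^a(X_b,X_c)$. Then $\sqrt{\det g}=e^{-\sigma}$, where $\sigma=\sigma(\beta)$.

Take zero shift, lapse $N=n(x)e^{-\sigma}$, and $\chi=-\partial_tg/2N$. Let $K$ be the matrix of $e^{-\sigma}\chi^\sharp$ in the frame $X_a$. Denote its diagonal by $v$, its strictly lower part by $P$, and its strictly upper part by $U$. Then $U^b_a=e^{-2(\beta^a-\beta^b)}P^a_b$ for $a>b$. The ADM evolution equations become
$$\partial_t\beta=nv,\qquad \partial_t\mathcal N=-2nU\mathcal N,\qquad \partial_tK=-2n[U,K]+nF,\tag{1}$$
where $F=e^{-2\sigma}(\mathrm{Ric}-N^{-1}\nabla^2N)^\sharp$. We use the diagonal and lower entries of the last equation; the others follow by symmetry.

With $\pi=K-\sigma(v)I$ and the coordinate divergence, the constraints are
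$$G(v,v)=e^{-2\sigma}\mathrm{Scal}-2\sum_{a>b}(P^a_b)^2e^{-2(\beta^a-\beta^b)},\tag{2}$$
$$\sum_a\operatorname{div}(\pi^a_bX_a)+G(v,X_b\beta)-\sum_{a,c}\pi^a_cC^c_{ba}=0.\tag{3}$$
Analytic solutions of (1) preserve them, by the Bianchi identity and Cauchy–Kovalevskaya uniqueness.

Define the *wall coefficients*
$$f_0=\tfrac12C^1_{d-1,d},\qquad f_i=P^{i+1}_i\quad(i\ge1).$$

**Lemma 1.** *The quantities $e^{-2\sigma}\mathrm{Scal}$ and $F^a_b$ for $a\ge b$ are finite sums of terms $e^{-2\omega(\beta)}p$. Here $\omega=\alpha_0+\sum_{i\ge1}m_i\alpha_i$ with integers $m_i\ge0$. The factor $p$ is a polynomial in $\mathcal N$ and derivatives of $\beta,\mathcal N,\log n$, with two derivatives in each monomial. The terms with $\omega=\alpha_0$ are*
$$e^{-2\sigma}\mathrm{Scal}:\ -2f_0^2e^{-2\alpha_0},\qquad F^a_a:\ 2f_0^2e^{-2\alpha_0}h_0^a,\qquad nF^a_b:\ \mathcal D^a_b(2nf_0e^{-2\alpha_0})\quad(a>b),$$
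*where*
$$\mathcal D^a_b\varphi=\tfrac12\delta_{b1}(\delta_{a,d-1}X_d\varphi-\delta_{ad}X_{d-1}\varphi)+c^a_b\varphi,\tag{4}$$
*and $c^a_b$ is linear in $\partial\mathcal N$ with coefficients polynomial in $\mathcal N$.*

*Proof.* Put $\alpha_{abc}=\sigma+\beta^a-\beta^b-\beta^c$ and $\mu_a=\sigma-\beta^a$. The scalar curvature formula in the orthonormal frame $e^{\beta^a}X_a$ gives, as in [DHN],
$$e^{-2\sigma}\mathrm{Scal}=-\tfrac14\sum_{a,b,c\text{ distinct}}(C^a_{bc})^2e^{-2\alpha_{abc}}+\sum_ae^{-2\mu_a}p_a,$$
with $p_a$ as in the statement. For $b<c$,
$$\alpha_{abc}-\alpha_0=(\beta^a-\beta^1)+(\beta^{d-1}-\beta^b)+(\beta^d-\beta^c),$$
$$\mu_a-\alpha_0=(\beta^{d-1}-\beta^1)+(\beta^d-\beta^a).$$
This proves the claim for $\mathrm{Scal}$.

For compactly supported variations at fixed $N$,
$$\delta\!\int Ne^{-\sigma}\mathrm{Scal}\,dx=\int\Big(-nF^{ab}+\big(\tfrac n2e^{-2\sigma}\mathrm{Scal}-e^{-\sigma}\Delta N\big)g^{ab}\Big)\delta g_{ab}\,dx.$$
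The term $e^{-\sigma}\Delta N$ contains only the exponentials $e^{-2\mu_a}$. Varying $\beta^a$ gives the claim for $F^a_a$.

For $a>b$ take $\delta\theta^b=\psi\theta^a$. This leaves all exponentials fixed, and the right side equals $-2\int nF^a_b\psi$. The claim follows, with $\mathcal D^a_b$ the adjoint of $\psi\mapsto\delta f_0$. The only part of $\delta f_0$ that differentiates $\psi$ is $\frac12\delta_{b1}(d\psi\wedge\theta^a)(X_{d-1},X_d)$, which gives (4). ∎

## 3. One bounce

Let $B(x_0,r)$ be the complex polydisc with real centre $x_0$ and radius $r$. We use the Cauchy–Kovalevskaya theorem in the following form. It follows from the usual statement (see [N] for continuous time dependence) by rescaling each polydisc of radius $r'$ to radius $1$.

**Lemma 2.** *There is $c>0$, depending only on the numbers of variables and unknowns, with the following property. Let $A^j,A^0$ be continuous in $t\in[0,1]$ and holomorphic in $x\in B(x_0,r)$ and $|Y|<2$, with $|A^j|\le cr'$ and $|A^0|\le c$. Then*
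$$\partial_tY=\sum_{j\geq 1}A^j(t,x,Y)\partial_jY+A^0(t,x,Y),\qquad Y|_{t=0}=0,$$
*has a unique solution holomorphic in $x$ on $[0,1]\times B(x_0,r-r')$, and $|Y|\le1$. The same holds for $t$ in the complex unit disc if the coefficients are holomorphic in $t$.*

Take vacuum data $(\beta,v,\mathcal N,P)$ on $B(x_0,r)$ and a wall $i$. Write $\alpha,h,f$ for $\alpha_i,h_i,f_i$, and define the functions
$$w=-\alpha(v),\quad \lambda=\log(f/w),\quad L=\alpha(\beta)-\lambda,\quad M=\sigma(\beta)^{1/2},$$
$$v^+=v+wh=S_iv,\qquad\beta^\circ=\beta+\frac Lwv,\qquad\beta^+=\beta^\circ+\frac Mwv^+.$$
For $-1\le t\le0$ put $n=L/w$ and $s=Lt$. For $0\le t\le1$ put $n=M/w$ and $s=Mt$. The *model solution* is
$$\bar\beta=\beta^\circ+\frac swv+\tfrac12\log(1+e^{2s})\,h,\qquad \bar v=v+f\bar\varphi\, h,\qquad\bar\varphi=\frac w{2f}(1+\tanh s),\tag{5}$$
together with the following, all other entries being constant in $t$:
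$$\begin{aligned}i=0:&\quad \bar P=P+\mathcal D\bar\varphi;\\ i\ge1:&\quad\bar\theta^i=\theta^i-\bar\varphi\theta^{i+1},\qquad\bar P^i_b=P^i_b-\bar\varphi P^{i+1}_b\ \ (b<i),\\ &\quad\bar P^a_{i+1}=P^a_{i+1}+\bar\varphi P^a_i\ \ (a>i+1).\end{aligned}\tag{6}$$

Since $\alpha(\bar\beta)=\lambda+\log(2\cosh s)$, we have $\partial_t\bar\varphi=2nfe^{-2\alpha(\bar\beta)}$. So the model exactly solves the *truncated system*, obtained from (1) by deleting every term with an exponential other than $e^{-2\alpha_i}$.

**Proposition 3.** *Let $\rho$ be sufficiently large and $\rho^{-3/2}\le r\le1$. Assume that on $B(x_0,r)$:*

1. *$|\beta|,|v|,|\mathcal N|,|\partial\mathcal N|,|P|,|w|^{-1},|f|^{-1}\le\rho^2$;*
2. *$f,w,L,\sigma(\beta)$ have arguments in $[-\pi/4,\pi/4]$;*
3. *$\operatorname{Re}\alpha_j\ge\rho^{1/3}$ at $\beta$ and $\beta^+$ for all $j$, and at $\beta^\circ$ for $j\neq i$.*

*Then the solution of (1) with these data at $t=-1$ exists on $[-1,1]\times B(x_0,r-\rho^{-2})$. It differs from the model by at most $\rho^{-100}$, together with two $x$-derivatives.*

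*Proof.* Call a quantity *moderate* if it is $O(\rho^A)$ for some fixed $A$, and *negligible* if it is $O(\rho^{-A})$ for every $A$. Shrinking the radius by $\rho^{-2}/4$ lets us differentiate such bounds.

Adjoin $q=\partial\beta$ and $\mathcal Q=\partial\mathcal N$ as unknowns, with the differentiated first two equations of (1). We get a first-order quasilinear system for a vector $Z$. It preserves the relations $q=\partial\beta$ and $\mathcal Q=\partial\mathcal N$.

We have $L=\alpha(\beta)-\lambda$ and $M=\alpha(\beta^+)-\lambda$, so both have real part at least $\rho^{1/3}/2$. Hence the model $\bar Z$ matches the data at $t=-1$ up to a negligible error.

By hypothesis 2, $|\cosh s|$ is bounded below, and $\bar\beta$ stays within $O(1)$ of the broken line through $\beta,\beta^\circ,\beta^+$. So on $|Z-\bar Z|<1$ the factor $e^{-2\alpha_i}$ is moderate and every other $e^{-2\alpha_j}$ is negligible. By Lemma 1, the truncated system has moderate coefficients there, and the deleted terms have negligible coefficients.

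The truncated system is triangular with respect to four ordered blocks:

- for $i=0$: $(\mathcal N,\mathcal Q)$, then $(\beta,v)$, then $q$, then $P$;
- for $i\ge1$: the entries of $\mathcal N,P$ unchanged in (6), then $(\beta,v)$, then the other entries of $\mathcal N,P$, then $(q,\mathcal Q)$.

Only the block $(\beta,v)$ depends on itself, and it does so without $x$-derivatives. Its diagonal linearization at $\bar Z$ is
$$\partial_s^2\,\delta\beta=-\operatorname{sech}^2\!s\;\alpha(\delta\beta)\,h,\qquad\delta v=w\,\partial_s\delta\beta.$$
The solutions are affine in $s$ on $\ker\alpha$. Along $h$ they are spanned by $\tanh s$ and $s\tanh s-1$, whose Wronskian is $1$. So the fundamental matrix and its inverse are moderate.

Subtract $\bar Z$ and the initial mismatch from $Z$, and conjugate by this fundamental matrix. The equation for the new unknown $Y=(Y_1,\dots,Y_4)$ has three kinds of terms:

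- linear terms in $Y,\partial Y$ that are strictly block triangular;
- terms of the form $O(|Y|^2)+O(|Y|)\partial Y$;
- terms with negligible coefficients.

The constants in the first two kinds are at most $\rho^A$, for a fixed $A$. Substitute $Y_j=\rho^{-A'+j(A+3)}\hat Y_j$ with $A'$ large and fixed. Every coefficient in the equation for $\hat Y$ is then $O(\rho^{-3})$ on $|\hat Y|<2$.

Reparametrize $t$ so that the coefficients are continuous at $t=0$, and apply Lemma 2 with $r'=\rho^{-2}/4$. We get $|\hat Y|\le1$. For $A'$ large, Cauchy's estimate gives the claim. ∎

At real $x$ the solution is real, $n$ is positive, and the metric is analytic and Ricci-flat on each of the two time intervals.

## 4. Good billiard orbits

Fix $o$ in the interior of the chamber with $G(o,o)=-1$. Fix a unit vector $\nu\perp o$ such that $o+\nu$ is not parallel to $e_d$. Identify $\{o,\nu\}^\perp$ with Euclidean $\mathbb R^{d-2}$. Define the null vectors
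$$\xi(z)=o+z+\sqrt{1-z\cdot z}\;\nu,\qquad V(z)=(1+z\cdot z)\,\xi(z).$$
Fix $\zeta_0>0$ so small that for complex $|z|_\infty\le4\zeta_0$ we have $|z\cdot z|\le1/10$ and $\mu_d(V)=-G(e_d,V)\ne0$. If $d=3$, then $V''(0)=2o+\nu$, so we may also require that
$$V''(z)\text{ is future timelike for real }|z|\le4\zeta_0.\tag{7}$$

For real $z$, let $\Gamma_z(T)$ be the unit-speed hyperbolic ray from $o$ towards $\xi(z)$, folded into the simplex by the reflection group. For small $\delta>0$ put
$$D(T)=\delta^{-1}\log(e+T)\quad(d=3),\qquad D(T)=\delta^{-1}(1+T)^4\quad(d\ge4).$$
Call $z\in[-\zeta_0,\zeta_0]^{d-2}$ *good* if, for every $T\ge0$, at most one of the numbers $\alpha_i(\Gamma_z(T))$ is less than $1/D(T)$. The good set is closed.

**Lemma 4.** *If $d\ge4$, the set of $z$ that are not good has measure $O(\delta^{1/2})$. If $d=3$ and $\delta$ is small, the good set has Hausdorff dimension $1$.*

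*Proof.* Both arguments are of a standard type in Diophantine approximation; compare [S]. Let $\Omega_u$ be the part of the simplex where two of the $\alpha_i$ are less than $u$. Note that $\alpha_i/\sqrt2$ is the hyperbolic sine of the distance to wall $i$.

*Case $d\ge4$.* In a compact part of the simplex, $\Omega_u$ has volume $O(u^2)$. In the half-space model a cusp is a Euclidean simplex of dimension $d-2\ge2$ times $[y_0,\infty)$. It contributes at most $C\int_{y_0}^\infty\min(1,uy)^2y^{1-d}dy$. Hence $\operatorname{vol}\Omega_u=O(u^{3/2})$.

The orbit of $o$ is uniformly separated. So any point has $O(e^{(d-2)l})$ images within distance $l+2$ of $o$, and the unfolded $\Omega_{2u}$ has volume $O(e^{(d-2)l}u^{3/2})$ in that ball.

A ray that enters $\Omega_u$ spends time at least $cu$ in $\Omega_{2u}$, which is bounded away from $o$. By polar coordinates, the directions that enter $\Omega_u$ during $[l,l+1]$ have measure $O(u^{1/2})$. Take $u=1/D(l)$ and sum over $l$.

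*Case $d=3$.* Each component of the unfolded $\Omega_u$ lies near one vertex of the tiling. Give each vertex a *marker*. A finite vertex is its own marker. For the ideal vertices, fix an invariant family of disjoint horoballs avoiding $o$ and the finite vertices. Mark the point at depth $1$ in the horoball on the ray from $o$ to the vertex. The markers are uniformly separated.

For a marker at distance $T$ from $o$, the corresponding component lies at distance at least $T-1$. It subtends an angle $O(ue^{-T})$ around the marker. So $z$ is good if it avoids, for each marker, an interval of length $Ce^{-T}/D(T)$ around the marker's direction.

Let $N_j=\lfloor D(j)^{1/3}\rfloor$, $l_0=1$ and $l_{j+1}=l_j/N_j$. Start with one interval of length $l_1$. At stage $j\ge1$, cut each surviving interval into $N_j$ equal pieces. Discard the pieces that meet the interval of a marker with $l_j<e^{-T}\le l_{j-1}$.

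For small $\delta$ these marker intervals are shorter than $l_{j+1}$. The markers relevant to one surviving interval lie within bounded distance of a geodesic segment of length $\log N_{j-1}$. Hence only $O(\log N_j)$ pieces are discarded, and at least half survive. Since $N_j\to\infty$ and $\log N_j=o(j)$, the mass distribution principle gives dimension $1$. ∎

Fix a good $z^*$, put $\xi=\xi(z^*)$, and let $R$ be large. The line $Ro+\tau\xi/R$ has $G$-square $-\rho^2$, where $\rho^2=R^2+2\tau$. It projects to the ray above, with $T=\log(\rho/R)$.

Folding the line gives a billiard orbit. Its $k$-th flight runs from $\beta_k^*$ to $\beta^*_{k+1}$ and ends on wall $i_k$, with $\beta_0^*=Ro$. Its velocity is
$$v_k^*=W_k\xi/R,\qquad W_0=1,\qquad W_{k+1}=S_{i_k}W_k.$$
Let $\rho_k,T_k,D_k$ be the values of $\rho,T,D$ at $\beta_k^*$.

**Notation.** At step $k$, $A\lesssim B$ means $|A|\le D_k^CB$, and $A\approx B$ means that both $A\lesssim B$ and $B\lesssim A$. The exponent $C$ is independent of $k,z^*,R$, of the data, and of the parameter $\eta$ introduced below.

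Put $\xi'=2o-\xi$. Decompose vectors as $Y=Y_+\xi+Y_-\xi'+Y_\perp$ with $Y_\perp\perp\xi,\xi'$.

**Lemma 5.** *The orbit is infinite, $i_k=0$ infinitely often, and*
$$\alpha_i(\beta^*_k)\ge\rho_k/D_k\ \ (i\ne i_{k-1}),\qquad\sigma(\beta_k^*)\ge\rho_k,\qquad|\beta_k^*|\lesssim\rho_k,\tag{8}$$
$$T_{k+1}-T_k\ge c/D_k,\qquad\rho_{k+1}\lesssim\rho_k,\qquad D_{k+1}\lesssim1,\tag{9}$$
$$|W_kY|\approx e^{-T_k}|Y_+|+e^{T_k}|Y_-|+|Y_\perp|,\tag{10}$$
$$|v_k^*|\approx-\alpha_{i_k}(v_k^*)\approx1/\rho_k.\tag{11}$$

*Proof.* Write $\Gamma=\sum\alpha_i(\Gamma)\Lambda_i$. We have $G(\Lambda_i,\Lambda_j)\le0$, strictly for $i\ne j$. So $G(\Gamma,\Gamma)=-1$ bounds the product of the two largest $\alpha_i(\Gamma)$, and goodness gives $|\Gamma(T)|\le CD(T)$. This yields (8). It also rules out an infinite flight, along which $|\Gamma|$ would grow exponentially.

The $S_i$ with $i\ge1$ generate a finite group, and a ray never returns to a chamber it has left. Hence $i_k=0$ infinitely often.

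The first bound in (9) follows from (8), because $i_k\ne i_{k-1}$. The others follow from $\cosh(T_{k+1}-T_k)\le CD_kD_{k+1}$ and $D(T+s)\le(1+s)^4D(T)$.

Up to the boost $\xi\mapsto e^{-T_k}\xi$, $\xi'\mapsto e^{T_k}\xi'$, the map $W_k$ is a Lorentz transformation taking $o$ to $\Gamma(T_k)$. That transformation and its inverse have norm $O(D_k)$. This gives (10) and $|v_k^*|\approx1/\rho_k$.

Finally, $\alpha_{i_k}$ falls from at least $\rho_k/D_k$ to $0$ in $\tau$-time at most $\rho_{k+1}^2$. This completes (11). ∎

By (9), for fixed $a>0$ and $C$,
$$\sum_{j\le k}\rho_j^a\lesssim\rho_k^a,\qquad\sum_{j\ge k}D_j^C\rho_j^{-a}\lesssim\rho_k^{-a}.$$
Also $(k+1)D_k^C\le\rho_k^a$ for all $k$ once $R$ is large. We use these facts without comment.

## 5. The open set of data

The parameters are chosen in this order: $\delta$ small, an integer $m$ large, $\eta>0$ small, and $R$ large. Put
$$\zeta=\eta Rx=(y,z)\in\mathbb C^2\times\mathbb C^{d-2},\qquad\mathbb D=\{|\zeta|_\infty<3\zeta_0\}.$$
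Let $Q$ be the real cube $|\zeta|_\infty\le\zeta_0+R^{-1/5}$. Let $\mathcal U$ be the set of vacuum data satisfying, in the entrywise supremum norm on $\mathbb D$,
$$\begin{gathered}\|\beta-Ro\|<\log R,\qquad\|Rv-V(z)\|<R^{-1/4},\qquad\|f_i-1\|<R^{-1/4},\\ \|\mathcal N-I\|<R^{-1/2},\qquad\|\partial_x\mathcal N\|<3,\qquad\|P\|<3.\end{gathered}\tag{12}$$
This set is open.

**Lemma 6.** *$\mathcal U$ is nonempty.*

*Proof.* Take $\theta^1=dx^1+2x^{d-1}dx^d$ and $\theta^a=dx^a$ for $a>1$, so that $f_0=1$. Take $P^a_b=\delta_{a,b+1}$ for $a<d$. Put $u=Rv$ and take $u^a=V^a$ for $1<a<d$. Take $\beta=(R+\psi(z))o$, where $\psi$ is a real-analytic solution, holomorphic for $|z|_\infty<4\zeta_0$, of
$$G(V,o)\,\partial_{\zeta^d}\psi=\partial_{\zeta^d}\mu_d(V)-2P^{d-1}_1/\eta.$$
The remaining unknowns are $u^1,u^d$ and the $P^d_b$.

Constraint (2) says that $G(u,u)$ equals an exponentially small function of $\zeta$ and $P$. Now $G(u,u)$ is affine in $u^d$, with coefficient $-2\mu_d(u)\ne0$. So (2) determines $u^d$.

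Divide (3) by $\eta R$ for $b<d$ and by $\eta$ for $b=d$. Only $X_d$ contains $\partial_d$, and $\pi^d_d=-\mu_d(v)$. We obtain
$$\partial_{\zeta^d}P^d_b=O(1/R),\qquad\partial_{\zeta^d}(u^1-V^1)=G(u-V,o)\,\partial_{\zeta^d}\psi+O(1/R).$$
The error terms are quasilinear in the tangential $\zeta$-derivatives of the unknowns, with coefficients $O(1/R)$. We include in them the exponentially small part of $u^d$.

Without the errors this is a system of ordinary differential equations, independent of $R$, with the solution $u^1=V^1$, $P^d_b=\delta_{d,b+1}$. Subtract this solution, remove the linear term by an integrating factor, and write the remaining unknown as $R^{-1/2}Y$. All coefficients become $O(R^{-1/2})$.

Lemma 2, with complex time proportional to $\zeta^d$, gives a solution near $\overline{\mathbb D}$. It is real at real points and satisfies (12). ∎

## 6. Infinitely many bounces

Fix data in $\mathcal U$, a point $y\in[-\zeta_0,\zeta_0]^2$, and a good $z^*$ with its billiard orbit. Put
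$$r_k=\frac{D_k^{-m}}{\eta\rho_k}.$$
By (9), $r_k-r_{k+1}\gtrsim r_k$.

Let $\mathbf z(u)$ be the $\mathbb R^{d-2}$-component of $u$ divided by $-G(o,u)$. Thus $\mathbf z(c\,\xi(z))=z$.

**Proposition 7.** *There are real points $x_k$, all with the given $y$-coordinate, and vacuum data $(\beta_k,v_k,\mathcal N_k,P_k)$ on nested polydiscs $B_k=B(x_k,r_k)$, as follows. The data for $k=0$ are the given ones. Proposition 3 applies to the $k$-th data with $i=i_k$ and $\rho=\rho_k$, and the solution at $t=1$ gives the next data.*

*Proof.* Put $u_k=RW_k^{-1}v_k$ and $\ell_i=\log f_i$. We prove the following on $B_k$ by induction.

- **(H1)** $\mathbf z(u_k(x_k))=z^*$, and $|x_k-x_{k-1}|\le\rho_{k-1}^{-90}$ if $k\ge1$.
- **(H2)** $|\beta_k-a_k\beta_k^*|\le\rho_k/D_k^2$ for a function $a_k$ with $|a_k-1|\le R^{-1/2}$. Also $\operatorname{Re}\alpha_i(\beta_k)\ge\rho_k^{1/3}$ for all $i$, and $|G(v_k,v_k)|\le\rho_k^{-90}$.
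- **(H3)** $|\mathcal N_k-I|\le R^{-1/4}$ and $|\partial\mathcal N_k|+|P_k|\le\rho_k^{1/10}$.
- **(H4)** Each $\ell_i$ is holomorphic and real at real points, with $|\ell_i|\le\frac1{100}\log\rho_k$ and $|\ell_i-\ell_i(x_k)|\le\frac1{10}$.

For $k=0$, Cauchy's estimate gives $\mathbf z(u_0)=z+O(R^{-1/4})$ in $C^1$ with respect to $\zeta$ on $|\zeta|_\infty\le2\zeta_0$. This determines $x_0$. The rest follows from (12) and (2).

Assume the construction and the hypotheses up to index $k$. In Steps 1 and 2 the exponents $C$ do not depend on $m$.

**Step 1: velocities.** For $j<k$, Proposition 3 and (10) give
$$u_{j+1}-u_j=O(\rho_j^{-98})\quad\text{in }C^2\big(B(x_j,r_j-\rho_j^{-2})\big).\tag{13}$$
Therefore
$$u_k=V(z)+O(R^{-1/4})\quad\text{on }B_k,\text{ with two }\zeta\text{-derivatives}.\tag{14}$$
By (H2), $u_k$ is almost null, so $u_k=c\,\xi(\mathbf z(u_k))+O(\rho_k^{-88})$ with $c=-G(o,u_k)$. By (14), both $c$ and $\mathbf z(u_k)$ vary by $O(D_k^{-m}e^{-T_k})$ on $B_k$.

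The vector $Y=\xi(\mathbf z(u_k))-\xi$ is a difference of null vectors. So $Y_-=G(Y,Y)/4$ is quadratically small. With $c_k=c(x_k)\in[\frac12,2]$, estimate (10) gives
$$v_k=c_kv_k^*+O(D_k^{C-m}/\rho_k).\tag{15}$$
For $m$ large, (11) shows that $w=-\alpha_{i_k}(v_k)$ has small argument and $|w|\approx1/\rho_k$. By (H4), $\lambda=O(\log\rho_k)$.

**Step 2: positions.** The definitions in Section 3 give the identity
$$S_i\beta^+=\beta+\frac{L+M}w\,v-\lambda h.$$
At step $j$ we have $|(L+M)/w|\le\rho_j^3$. Apply $W_j^{-1}$, sum over $j<k$, and replace $u_j$ by $u_k$ using (13). This yields
$$W_k^{-1}\beta_k=Ro+\kappa u_k+Y,\qquad Y=\sum_{j\le k}W_j^{-1}O(\log\rho_j),$$
for some scalar function $\kappa$.

By (10), $|Y_-|\le\sum_jD_j^Ce^{-T_j}\log\rho_j\le R^{1/2}/2$. Write
$$Y=2Y_-o+(Y_+-Y_-)\xi+Y_\perp.$$
By (10) again, $W_k$ maps the last two terms to a vector of size $\lesssim(k+1)\log\rho_k$. With $a_{k+1}=1+2Y_-/R$ we get
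$$\beta_k\in a_{k+1}W_kRo+\mathbb Cv_k+O(\rho_k^{1/2}).$$

Now $W_kRo=\beta^*_{k+1}-\tau v_k^*$ with $\tau\lesssim\rho_k^2$. By (15),
$$\beta^\circ=a_{k+1}\beta_{k+1}^*+\kappa'v_k+O(D_k^{C-m}\rho_k)$$
for some scalar $\kappa'$. Apply $\alpha_{i_k}$, which equals $\lambda$ at $\beta^\circ$ and $0$ at $\beta_{k+1}^*$. This bounds $\kappa'w$, and hence $\kappa'v_k$, by an error of the same form. Since $\beta^+-\beta^\circ\lesssim\rho_k^{1/2}$, we conclude that
$$\beta^\circ,\ \beta^+=a_{k+1}\beta^*_{k+1}+O(D_k^{C-m}\rho_k).\tag{16}$$

Fix $m$ so large that this error is at most $\frac12\rho_{k+1}/D_{k+1}^2$. Then (8), (16) and (H2)–(H4) give all the hypotheses of Proposition 3. For the active wall we use two facts. First, $L$ is relatively close to $\alpha_{i_k}(\beta_k^*)>0$. Second, $\alpha_{i_k}(\beta^+)=\lambda+M$ has real part at least $\rho_k^{1/2}/2$.

Proposition 3 now gives the next data. They satisfy (H2), by (16) and (2). By (13) and (14) for the new index, we can solve $\mathbf z(u_{k+1}(x_{k+1}))=z^*$ as required in (H1). Then $B_{k+1}\subset B(x_k,r_k-\rho_k^{-2})$.

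We record one consequence of (8) and (16):
$$\text{for real }x\in B_k,\ \ i_k\text{ is the first wall met by the ray }\beta_k(x)+\tau v_k(x).\tag{17}$$

**Step 3: wall coefficients.** From now on the exponents $C$ may depend on $m$. Let $\varphi=w/f_{i_k}$, the final value of $\bar\varphi$ up to a negligible error. By (H4) and Cauchy's estimate, on $B_{k+1}$,
$$\varphi\lesssim\rho_k^{-0.99},\qquad\partial\varphi\lesssim\rho_k^{0.01}.$$
By (6), the increment of $\mathcal N$ is $\lesssim\rho_k^{-0.99}$, and those of $\partial\mathcal N$ and $P$ are $\lesssim\rho_k^{0.01}$. Summing over all steps gives (H3).

In the increments of the $f_i$, the terms without $\partial\varphi$ are $O(|\varphi|\rho_k^{1/10})=O(\rho_k^{-4/5})$. A derivative of $\varphi$ can occur in only two ways.

- If $i_k=0$, it occurs by (4) in $P^{d-1}_1$ and $P^d_1$. One of these is a wall coefficient only if $d=3$.
- If $i_k=1$, it occurs in $f_0$ through $-\frac12(d\varphi\wedge\theta^2)(X_{d-1},X_d)$. This vanishes unless $d=3$.

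So for $d\ge4$ all increments are $O(\rho_k^{-4/5})$. Hence $f_i=1+O(R^{-1/4})$, and (H4) holds. This proves the proposition for $d\ge4$.

For $d=3$ the same argument handles $f_2$. The coefficients $f_0$ and $f_1$ are treated next.

## 7. The wall coefficients in 3+1 dimensions

Let $d=3$, $X=X_3$ and $J=2f_0f_1$. Throughout this section $i\in\{0,1\}$. Write $\Delta_j$ for the increment at step $j$.

By (4) and (6), a bounce on wall $i$ adds $\frac12X(w/f_i)$ to $f_{1-i}$. The sign is the same for both walls. All other changes are $O(\rho_j^{-4/5})$.

Put $J_j=J(x_j)$ at step $j$, and $\eta_j=\eta/J_j$. We add one more induction hypothesis, which holds for $k=0$:

- **(H5)** $\eta_k\le\eta^{1/2}(1+T_k)^{-1/8}$.

Since $D$ grows logarithmically, (H5) makes $D_k^C\eta_k$ as small as we wish, for any fixed $C$, once $\eta$ is small. By (H4), $\rho_j^{-1/4}\le\eta_j^3$ once $R$ is large.

Let $B_j'$ be the polydisc concentric with $B_j$ of radius $(r_j+r_{j+1})/2$. It contains $B_{j+1}$. Cauchy's estimate from $B_j$ to $B_j'$ costs a factor $\lesssim\eta\rho_j$. In particular $Xv_j\lesssim\eta$ and $wX\ell_i\lesssim\eta$ on $B_j'$. So on $B_{j+1}$, for $j\le k$,
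$$\Delta_j\ell_{1-i}=\delta_{i,i_j}\log\Big(1+\frac{Xw-wX\ell_i}J\Big)+O(\rho_j^{-3/4}).\tag{18}$$

**Step 4: proof of (H4).** By (18), $\Delta_j\ell_i\lesssim\eta_j$. By (9) and (H5), this is at most $(T_{j+1}-T_j)/200$. Summing gives the first bound in (H4). It also gives $\eta_{k+1}\le2\eta_k$ and
$$\eta_j\le2\eta_l(\rho_l/\rho_j)^{1/100}\qquad(j\le l\le k+1).\tag{19}$$

A holomorphic function bounded by $A$ on $B_j$ has oscillation $O(Ar_l/r_j)$ on $B_l$. Apply this to the initial $\ell_i$ and to each increment. With (19) we get, at step $l\le k+1$,
$$\sup_{B_l}|\ell_i-\ell_i(x_l)|\lesssim\sum_{j\le l}\eta_j\rho_j/\rho_l\lesssim\eta_l.\tag{20}$$
This proves (H4). It remains to prove (H5), which requires $J_k$ to grow.

**Step 5: the first-order terms telescope.** Let $\omega_i=-G(\Lambda_i,v)$. Since $G(\Lambda_i,h_{i'})=\delta_{ii'}$, a bounce on wall $i$ lowers $\omega_i$ by $w$. A bounce on any other wall leaves it unchanged, up to the error of Proposition 3. The vector field $X$ changes by $\lesssim\rho_j^{-0.99}$. Hence
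$$\Delta_j(X\omega_i)=-\delta_{i,i_j}Xw+O(\rho_j^{-3/4}).\tag{21}$$
Define the corrected quantities
$$\hat\ell_{1-i}=\ell_{1-i}+\frac{X\omega_i}J,\qquad\hat J=J+X\omega_0+X\omega_1.$$

By (20), $wX\ell_i/J\lesssim\eta_j^2$ on $B_j'$. Also $J$ changes by a relative amount $\lesssim\eta_j$. So (18) and (21) give $\Delta_j\hat\ell_i\lesssim\eta_j^2$ on $B'_{j+1}$.

At step $0$ we have $|\partial\hat\ell_i|\le D_0^C\eta^2R$ near $x_0$. Differentiate the increments by Cauchy's estimate and sum, using (19). At step $l\le k$ we obtain
$$X\hat\ell_i(x_l)\lesssim\eta^2R+\sum_{j<l}\eta\rho_j\eta_j^2\lesssim\eta^2R+\eta\rho_l\eta_l^2.\tag{22}$$

**Step 6: the second-order term has a sign.** By (H3), $X=\partial_3+O(R^{-1/4})$. By (14) and (H3), at the real point $x_l$,
$$X^2\omega_i=-\eta^2R\;G\big(W_l^{-1}\Lambda_i,\ V''(z)+O(R^{-1/4})\big)+O(\rho_l^{1/5}).$$
The vectors $\Lambda_0=\frac12(1,1,1)$ and $\Lambda_1=(0,1,1)$ are future *timelike*. So $W_l^{-1}\Lambda_i$ is future timelike, with Euclidean norm at least $c\|W_l\|\gtrsim\rho_l/R$. By (7), the second argument of $G$ lies in a fixed compact subset of the open future cone. Therefore
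$$X^2\omega_i(x_l)\ge D_l^{-C}\eta^2\rho_l.\tag{23}$$

Now
$$X\ell_{1-i}=X\hat\ell_{1-i}-\frac{X^2\omega_i}J+\frac{X\omega_i\,XJ}{J^2}.$$
The last term is $\lesssim\eta\rho_l\eta_l^2$ by (20). By (H5), terms of this size are absorbed by the contribution of (23). Multiply by $-w$, where $w>0$ and $w\approx1/\rho_l$. With (22), for both values of $i$,
$$-wX\ell_i(x_l)\ge D_l^{-C}\eta^2/J_l-D_l^C\eta^2e^{-T_l}.\tag{24}$$

By (18) and (21), $\Delta_l\hat J=-wX\ell_{i_l}+O(\rho_l^{-1/2})$ if $i_l\ne2$. If $i_l=2$, then $\Delta_l\hat J=O(\rho_l^{-1/2})$. Moving from $x_l$ to $x_{l+1}$ causes a smaller error. So the values $\hat J_l=\hat J(x_l)$ satisfy
$$\hat J_{l+1}-\hat J_l\ge\mathbf 1_{i_l\ne2}\,D_l^{-C}\eta^2/J_l-\epsilon_l,\qquad\epsilon_l\geq 0,\quad\sum_l\epsilon_l\le\tfrac1{10},\tag{25}$$
for $\eta$ small and $R$ large.

Moreover $\hat J_l/J_l-1\lesssim\eta_l$ is small for $l\le k+1$, and $J_0$ is close to $2$. Hence (25) gives $J_{k+1}\ge1$ and $J_l\le2J_{k+1}$ for $l\le k$.

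Consecutive walls differ, so at least every second $i_l$ is not $2$. Also $T_{k+1}\lesssim k+1$ by (9). Summing (25), and using $J_{k+1}\ge1$, we find
$$J_{k+1}^2\ge D_{k+1}^{-C}\,\eta^2(1+T_{k+1}).$$
Thus $\eta_{k+1}$ is at most both $\eta$ and $D_{k+1}^C(1+T_{k+1})^{-1/2}$. Interpolating,
$$\eta_{k+1}\le\eta^{2/3}D_{k+1}^{C/3}(1+T_{k+1})^{-1/6}.$$
For small $\eta$ this implies (H5). Proposition 7 is proved. ∎

In particular $f_0f_1\to\infty$ when $d=3$. So these wall coefficients do not freeze, although they do converge when $d\geq4$.

## 8. Proof of the Theorem

**The set $E$.** For $d\ge4$, discard the good $z^*$ whose orbit is not dense in the phase space of the hyperbolic billiard. They form a Borel null set. Indeed, the geodesic flow of a finite-volume hyperbolic orbifold is ergodic [H], and density of a forward orbit depends only on its endpoint.

For each remaining $(y,z^*)$ let $x=\lim x_k$. Then $|x-x_k|\le\rho_k^{-89}$. Let $E$ be the set of these limits.

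By (17) and analytic uniqueness, the constructions for different $(y,z^*)$ are compatible. Near a real point lying in both of their polydiscs $B_k$, they use the same walls $i_0,\dots,i_k$, the same lapses and the same solutions.

Put $\Theta_k=\mathbf z(u_{k+1})-\mathbf z(u_k)$. By (H1) and (14),
$$z^*=\mathbf z(u_0(x))+\sum_k\Theta_k(x).$$
In particular $z(x)=z^*+O(R^{-1/4})$, so $E\subset Q$.

Compare two constructions, the second marked by primes. If $|x-x'|\le\frac12\max(r_{k+1},r'_{k+1})$, then both points lie in one of the two polydiscs. By compatibility we can then use the derivative bound in (13). Otherwise we use the supremum bound in (13) for each term separately. In both cases
$$|\Theta_k(x)-\Theta_k'(x')|\le\big(\rho_k^{-90}+(\rho_k')^{-90}\big)|x-x'|.$$
Summing over $k$,
$$\big|(z^*-z^{*\prime})-(z(x)-z(x'))\big|\le CR^{-1/4}|\zeta(x)-\zeta(x')|.$$
So the map $(y,z^*)\mapsto\zeta(x)$ is bi-Lipschitz, with constants $1+O(R^{-1/4})$. Lemma 4 now gives the stated dimension and measure of $E$.

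**The spacetime, and (d).** Shift time so that step $k$ occupies $2k\le t\le2k+2$. Take it over the union of the real parts of all the polydiscs $B_{k+1}$. Adjacent slabs induce the same analytic data on their common slice. In Gaussian coordinates about that slice, both coincide with the unique analytic development. So the slabs glue to an analytic vacuum spacetime.

In slab $k$ over $B_{k+1}$, the coordinate speed of a causal curve is at most $n\sum_ae^{-\mu_a}|X_a|$. Each $\mu_a$ contains both $\alpha_0$ and $\alpha_1$, so this speed is negligible in $\rho_k$.

A past-directed causal curve from $\gamma_x$ therefore stays within $\rho_k^{-50}$ of $x$ while in slab $k$. This is far smaller than $r_{k+1}$, so the curve reaches $t=0$. The same holds for curves starting near $\gamma_x$.

Hence $\gamma_x$ and its past lie in the domain of dependence of the initial slice. That domain embeds as a causally convex subset of the maximal development [CG]. This also proves (d).

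**Proof of (b).** By (H1), Step 1 and $|x-x_k|\le\rho_k^{-89}$, we have $v_k(x)=c_kv_k^*+O(\rho_k^{-80})$. Throughout slab $k$, $\operatorname{tr}K\approx1/\rho_k$.

In the orthonormal frame, $K$ has diagonal $v$ and off-diagonal entries $P^a_be^{-(\beta^a-\beta^b)}$. If $i_k=0$, the off-diagonal entries are negligible, and (5) gives the stated segment.

If $i_k\ge1$, one $2\times2$ block remains. In the model its trace is constant. Its discriminant is $w^2\tanh^2s+w^2\operatorname{sech}^2s=w^2$, so its eigenvalues are constant too.

**Proof of (c).** By Lemma 1, the ratio is at most $o(1)$, and it tends to $0$ along $t=2k$. If $i_k=0$, then at $t=2k+1$ it is at most
$$-\frac12\Big(\frac{\alpha_0(v_k^*)}{\sigma(v_k^*)}\Big)^2+o(1).$$
For $d\ge4$, density of the orbit bounds this away from $0$ along a subsequence.

For $d=3$, write the exponents as $(-u,1+u,u+u^2)/(1+u+u^2)$ with $u\ge1$. The BKL map sends $u\ge2$ to $u-1$. So infinitely many curvature bounces have $u\le2$, and at those $|\alpha_0(v_k^*)|/\sigma(v_k^*)\ge4/7$.

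**Proof of (a).** In slab $k$ we have $\sigma(\beta)\ge\rho_k/2$ and $n\le\rho_k^3$. So the length of $\gamma_x$ is at most $\sum_k2\rho_k^3e^{-\rho_k/2}<\infty$.

At $t=2k$, all $e^{-\alpha_{abc}}$ and $e^{-\mu_a}$ are negligible. Hence so are the orthonormal components of $e^{-2\sigma}\mathrm{Riem}(g)$ and $e^{-2\sigma}\nabla\chi$. The Gauss and Codazzi equations and Ricci-flatness give the Kretschmann scalar as
$$4e^{4\sigma(\beta)}\Big(\sum_{a<b}(v^av^b)^2+\sum_a(v^a)^2\big(\sigma(v)-v^a\big)^2+\text{negligible}\Big).$$

Suppose $i_k=0$. Then $\alpha_0(v)=-w$, and $\alpha_0$ has nonnegative coefficients with sum $d-1$. So some $v^a\le-w/d$. Since $\sigma(v)>0$, the Kretschmann scalar is at least $e^{2\rho_k}(w/d)^4$ for large $k$. As $w\approx1/\rho_k$, this tends to infinity along the infinitely many $k$ with $i_k=0$. ∎
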